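\documentclass[12pt]{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\OO}{\mathbb O}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfL}{\mathbf L}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfT}{\mathbf T}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\WF}{{}^{\bar k}\mathrm{WF}}
\newcommand{\AZ}{\mathsf{AZ}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
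\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Trans}{Trans}

\title{Bounding the wavefront set by cyclic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The upper bound conjecture of Ciubotaru--Kim and Hazeltine--Liu--Lo--Shahidi bounds the geometric wavefront set of an irreducible representation of a $p$-adic group in terms of the Langlands parameter of its Aubert--Zelevinsky dual.
For $p$ large we show that it holds for any local Langlands correspondence with the usual normalisation and the standard character identities of endoscopy and cyclic base change.
The result covers every depth and every group split over an unramified extension, including the exceptional groups.
It rests on two unconditional theorems about characters near the identity.
For the principal series of split groups we prove the conjecture without assuming any character identity.
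\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\bfG$ be a connected reductive group over a $p$-adic field $k$, and let $X$ be an irreducible smooth complex representation of $\bfG(k)$.
By a theorem of Howe and Harish-Chandra, the character of $X$ agrees near the identity with the Fourier transform of a distribution
$$D_X=\sum_{\OO}c_\OO(X)\,\mu_\OO ,$$
where the $\mu_\OO$ are the nilpotent orbital integrals on $\mf g(k)$.
The largest geometric orbits that meet the support of $D_X$ form the \emph{geometric wavefront set} $\WF(X)$.
They govern the degenerate Whittaker models of $X$ \cite{MW}, and so they limit the Fourier coefficients of every automorphic representation with local component $X$.

A basic problem is to relate this analytic invariant to the dual group $G^\vee$.
Write $\OO^\vee(X)$ for the nilpotent orbit of $G^\vee$ given by the $\mathrm{SL}_2$ in the Langlands parameter of $X$.
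Write $\AZ$ for the Aubert--Zelevinsky involution, and $d$ for the Barbasch--Vogan duality from orbits of $G^\vee$ to geometric orbits of $\bfG$.

\begin{conjecture}[Upper bound conjecture \cite{CK,HLLS}]\label{conj}
Every $\OO\in\WF(X)$ satisfies
$$\OO\le d\big(\OO^\vee(\AZ(X))\big).$$
\end{conjecture}

For anti-tempered representations this is the inequality in the local form of Jiang's conjecture on Arthur packets; see \cite{HLLS,LiSh}.
The case of $\mathrm{GL}_n$ is contained in \cite{MW}.
Waldspurger \cite{Wa3} treated anti-tempered unipotent representations of $\mathrm{SO}(2n+1)$.
Okada \cite{Ok} computed the wavefront sets of spherical Arthur representations of split groups, and Ciubotaru, Mason-Brown and Okada \cite{CMO} extended this to unipotent representations with real infinitesimal character.
The cases verified in \cite{CK} include $G_2$ and depth-zero supercuspidal representations of classical groups.
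For split classical groups and large $p$, Atobe and Ciubotaru \cite{AC} identify the orbits of maximal dimension attached to an Arthur packet, and they obtain Conjecture \ref{conj} under a further condition.
Their argument, like that of \cite{LiSh}, passes through twisted $\mathrm{GL}_N$, which has no counterpart for an exceptional group.
For a general quasi-split group, Lo \cite{Lo} has deduced the case of generic $X$ from expected properties of the local Langlands correspondence.

For a general group the conjecture refers to a correspondence that is itself conjectural, so one has to say which of its properties may be used.
We use four, all standard, and state them in Section \ref{sec:hyp}.
They are compatibility with the Langlands classification (L), the unramified normalisation (U), the endoscopic character identities (E), and the character identity for cyclic base change (B).
None of them mentions wavefront sets.

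\begin{theorem}\label{thm:A}
[Theorem \ref{thm:main}]
Suppose that $\bfG$ splits over an unramified extension of $k$ and that $p$ exceeds a constant depending only on the semisimple rank of $\bfG$.
For any local Langlands correspondence satisfying \textup{(L), (U), (E)} and \textup{(B)}, Conjecture \ref{conj} holds for every irreducible representation of $\bfG(k)$.
\end{theorem}

There is no restriction on the depth, the cuspidal support or the infinitesimal character of $X$, and all forms of $F_4$, $E_7$ and $E_8$ are allowed.
We stress that (E) and (B) are hypotheses: we do not prove them, and they are not known in general.
We also say nothing about small $p$, about ramified groups, or about whether the bound is attained.

Our starting point is the idea of Okada \cite{Ok}, which builds on Barbasch--Moy \cite{BM}.
One reads the wavefront set on the reductive quotients of the parahoric subgroups, regards these as pseudo-Levi subgroups over the maximal unramified extension, and reaches $G^\vee$ through Springer theory and Sommers' duality.
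In \cite{Ok} this is done for representations of depth zero.
We apply it to the distribution $D_X$ itself, for which depth plays no role.
To each nilpotent distribution and each point of the building we attach a class function on a coset of the local Weyl group.
These functions lose information in general.
However, a positivity argument shows that they determine the wavefront set of an actual representation, and they behave simply under endoscopy.
This leads to our first unconditional result.

\begin{theorem}\label{thm:B}
[Theorem \ref{thm:endo}, Proposition \ref{prop:bounded}]
Let $\bfG$ and $p$ be as above, and let $\OO^\vee$ be a nilpotent orbit of $G^\vee$.
Suppose that $D_X$ is a sum of transfers of stable nilpotent distributions $D^\bfH$, from endoscopic groups $\bfH$ defined by elements of finite order.
Suppose that for each unramified $\bfH$ there is an orbit $\OO_H^\vee\subset\OO^\vee$ of $H^\vee$ such that the transfer of $D^\bfH$ to every inner form of $\bfH$ is supported in the closure of $d_H(\OO_H^\vee)$.
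Then every $\OO\in\WF(X)$ satisfies $\OO\le d(\OO^\vee)$.
\end{theorem}

By induction on the group, Theorem \ref{thm:B} controls every endoscopic term in the character of an anti-tempered representation except the stable one.
It follows that the bound holds for a whole packet as soon as it holds for the stable character, or for a single member.
The stable character is handled by our second unconditional result.

\begin{theorem}\label{thm:C}
[Theorem \ref{thm:bc}]
Let $k'/k$ be cyclic with Galois group $\langle\sigma\rangle$.
Near $\sigma$, the twisted character of a representation $X'$ of $\bfG(k')$ involves only orbits in the closure of $\WF(X')$.
\end{theorem}

Local Galois groups are solvable.
After finitely many cyclic extensions the group is therefore split and the parameter is unramified.
The packet then has a spherical member, which satisfies the bound by Okada's theorem, and Theorems \ref{thm:B} and \ref{thm:C} carry the bound back down the tower.

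For the principal series the local Weyl group representations can be read from a Hecke algebra, and no character identity is needed.

\begin{theorem}\label{thm:D}
[Theorem \ref{thm:ps}]
Let $\bfG$ be split and $p$ large.
Conjecture \ref{conj} holds, for the correspondence of \cite{ABPS}, for every irreducible subquotient of every principal series of $\bfG(k)$.
\end{theorem}

Several ingredients are adapted from earlier work.
Inverting endoscopic identities to study germs of characters goes back to Shahidi \cite{Sh}.
Twisted germs were related to Whittaker models by Konno \cite{Kon} and Varma \cite{Va}; Theorem \ref{thm:C} is close to their results, and we give a short direct proof.
Both ideas are used in \cite{AC,LiSh}.
The transfer of Green functions follows Waldspurger \cite{Wa2}, Kazhdan--Varshavsky \cite{KV} and DeBacker--Reeder \cite{DR}, and Proposition \ref{prop:depth0} uses the descent argument of \cite{DeB2}.
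The new points are Theorem \ref{thm:B}, which is uniform in the group, and the use of solvable base change in place of transfer to $\mathrm{GL}_N$.

\section{Nilpotent Distributions and the Building}

\paragraph{Basic Notation}
Let $k$ be a finite extension of $\mathbb Q_p$, with uniformiser $\varpi$, residue field $\Fq$ and maximal unramified extension $K$.
The group $\bfG$ is always split over $K$, and $\bfG^*$ is its quasi-split inner form.
For a point $x$ of the building, $\bfG_{x,r}$ and $\mf g_{x,r}$ are the Moy--Prasad filtrations of $\bfG(k)$ and $\mf g(k)$.
The reductive quotient at $x$ is $\bfL_x$, with Lie algebra $\mathbf l_x$.
Fourier transforms are formed with an additive character $\psi$ and an invariant form $\ms B$ for which the annihilator of $\mf g_{x,r}$ is $\mf g_{x,(-r)+}$.

We take $p$ so large that it is prime to the order of the Weyl group, that $\ms B$ exists, and that the results of \cite{DeB1,Kaz,Lu3,AA} apply.
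We also require the Lie algebra of every unramified maximal torus to contain an integral element on which all roots take unit values.
All this holds once $p$ exceeds a constant depending only on the semisimple rank.
It therefore persists when $k$ is replaced by a finite extension, or $\bfG$ by a Levi subgroup or an unramified endoscopic group.

Let $G$ be the complex group with the same root datum as $\bfG$, with roots $\Phi$ and Weyl group $W$.
Write $Q$, $Q^\vee$, $P^\vee$ for the root, coroot and coweight lattices, and put $V=Q^\vee\otimes\R$, $V^*=Q\otimes\R$.
We identify geometric nilpotent orbits, in characteristic zero or in good characteristic, with the set $\mathcal N_o$ of nilpotent orbits of $G$.
The letter $Z$ denotes a non-empty closed union of nilpotent orbits.

For $x\in V$ let $\Phi_x=\{\alpha:\langle x,\alpha\rangle\in\Z\}$.
This is the root system of a pseudo-Levi subgroup of $G$, whose Weyl group is $W_x=\{w:x-wx\in Q^\vee\}$.
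We identify $W_x$ with the stabiliser of $x$ in $W\ltimes Q^\vee$.
Dually, for $y\in V^*$ the group $W^y=\{w:y-wy\in Q\}$ is the Weyl group of a pseudo-Levi subgroup of $G^\vee$.

The Springer correspondence is normalised so that the trivial representation has regular support.
For $F\in\Irr(W_x)$ let $\OO_x(F)\in\mathcal N_o$ be the $G$-saturation of the Springer support of $F$.
For an irreducible representation $E$ of a Weyl group, $E^{sp}$ is the special representation in its family and $\OO^{sp}(E)$ is the Springer support of $E^{sp}$.
A subscript indicates the group when it is not $G$.
If $a$ is a function on a coset $W'\omega$ of a finite group $W'$, the \emph{types} of $a$ are the irreducible constituents of the $W'$-module spanned by its left translates.

\paragraph{Points and Frobenius Elements}
Identify a Frobenius-stable apartment of the reduced building of $\bfG^*(K)$ with $V$, so that $0$ is a rational hyperspecial point and Frobenius acts by a diagram automorphism $\vartheta$.
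A \emph{pair} $(x,\omega)$ consists of $x\in V$ and an affine map $\omega\in(W\ltimes P^\vee)\vartheta$ that fixes $x$.
We write $\dot\omega\in W\vartheta$ for the linear part.

Twisting Frobenius by a representative of $\omega\vartheta^{-1}$ gives an inner form of $\bfG^*$ whose building contains $x$.
Every point of the building of every inner form arises in this way, and we speak of a pair \emph{for} $\bfG$ when the inner form is $\bfG$.
The group $\bfL_x$ has root system $\Phi_x$.
Up to conjugacy its maximal tori are the $\bfT_{\omega'}$ with $\omega'\in W_x\omega$, where Frobenius acts on cocharacters by $\dot\omega'$.
They lift to unramified maximal tori of $\bfG$, which we denote by the same symbols (see \cite{DR}).

\subsection{Restriction to the Reductive Quotients}

\paragraph{The Lifting Map}
Let $\mathcal C\in\mf g_{x,r}/\mf g_{x,r+}$ be a coset containing a nilpotent element.
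We use the following facts.
The first two are from \cite[Sections 4, 5]{DeB1} and the third is from \cite[Section 2.1]{Ok}.
\begin{enumerate}
\item[(D1)] There is an $\mf{sl}_2$-triple with $\ms e\in\mathcal C$, $\ms h\in\mf g_{x,0}$, $\ms f\in\mf g_{x,-r}$, whose cocharacter lies in a maximal split torus with $x$ in its apartment.
The orbit $\mathcal L(\mathcal C)$ of $\ms e$ depends only on $\mathcal C$.
Every nilpotent orbit of $\bfG(k)$ arises with $r=0$.
\item[(D2)] Every nilpotent orbit that meets $\mathcal C$ has $\mathcal L(\mathcal C)$ in its closure, and $\mathcal L(\mathcal C)\cap\mathcal C$ is a single $\bfG_{x,0+}$-orbit.
\item[(D3)] If $r=0$, so that $\mathcal C$ is a nilpotent element $\ms y\in\mathbf l_x(\Fq)$, the geometric orbit of $\mathcal L(\mathcal C)$ is the $G$-saturation of the orbit of $\ms y$ in the pseudo-Levi with roots $\Phi_x$.
We denote it by $G.\ms y$.
\end{enumerate}

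A \emph{nilpotent distribution} is a linear combination $D=\sum c_\OO\mu_\OO$ of nilpotent orbital integrals on $\mf g(k)$.
Its \emph{dilates} are its images under multiplication by the squares $t^2$, $t\in k^\times$.
They have the form $\sum|t|^{-\dim\OO}c_\OO\mu_\OO$, and so have the same support as $D$.
Define an $\bfL_x(\Fq)$-invariant function on $\mathbf l_x(\Fq)$ by
$$m_{D,x}(\ms y)=D(1_{\ms y+\mf g_{x,0+}}).$$
It is supported on nilpotent elements.

\begin{lemma}\label{lem:support}
$D$ is supported in $Z$ if and only if $m_{D,x}(\ms y)=0$ for all $x$ and all nilpotent $\ms y$ with $G.\ms y\not\subset Z$.
\end{lemma}
\begin{proof}
If $D$ is supported in $Z$ and $m_{D,x}(\ms y)\ne0$, an orbit in $Z$ meets the coset $\ms y$.
Then $G.\ms y\subset Z$ by (D2) and (D3).

Otherwise choose $\OO\not\subset Z$ of maximal dimension with $c_\OO\ne0$, and a coset $\ms y$ that lifts to $\OO$.
Any other nilpotent orbit meeting this coset has $\OO$ in its closure, so it has larger dimension and is not in $Z$.
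Hence $m_{D,x}(\ms y)=c_\OO\,\mu_\OO(1_{\ms y+\mf g_{x,0+}})\ne0$.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $X$ be a representation of finite length.
\begin{enumerate}
\item[(1)] There is a dilate $D$ of $D_X$ with $m_{D,x}\ge0$ for all $x$.
\item[(2)] Suppose $X$ is a subquotient of the representation parabolically induced from an irreducible representation $X_M$ of a Levi subgroup $\bfM(k)$.
If $D_{X_M}$ is supported in the closure of $d_M(\OO_M^\vee)$, then $D_X$ is supported in the closure of $d(G^\vee.\OO_M^\vee)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r$ be a large even integer.
The coset $\varpi^{-r}(\ms y+\mf g_{x,0+})$ defines a character of $\bfG_{x,r}/\bfG_{x,r+}$.
By the local character expansion, the multiplicity of this character in $X$ is a positive constant times the value of $D_X$ on the coset.
There are finitely many facets up to conjugacy, so one $r$ works for all $x$.
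This proves (1).

Multiplicities can only decrease on passing to a subquotient.
By Lemma \ref{lem:support} it therefore suffices to prove (2) for the induced representation.
Its germ is supported in the closure of the orbit induced from $d_M(\OO_M^\vee)$ \cite[II.1.3]{MW}, and that orbit is $d(G^\vee.\OO_M^\vee)$ \cite[Appendix]{BV}.
\end{proof}

\subsection{Class Functions on the Local Weyl Groups}

Let $(x,\omega)$ be a pair for $\bfG$.
For $\omega'\in W_x\omega$ let $Q_{\omega'}$ be the Green function of $\bfT_{\omega'}$, viewed on the nilpotent elements of $\mathbf l_x(\Fq)$.
Put
\begin{equation}\label{eq:a}
a_{D,x}(\omega')=\frac{|\bfT_{\omega'}(\Fq)|}{|\bfL_x(\Fq)|}\sum_{\ms y}m_{D,x}(\ms y)\,Q_{\omega'}(\ms y).
\end{equation}

\begin{definition}
A nilpotent distribution $D$ is \emph{$Z$-bounded} if, for every dilate $D'$ of $D$ and every pair for $\bfG$, each type $F$ of $a_{D',x}$ satisfies $\OO_x(F)\subset Z$.
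\end{definition}

The $Z$-bounded distributions form a vector space.

\begin{proposition}\label{prop:bounded}
\leavevmode
\begin{enumerate}
\item[(1)] A nilpotent distribution supported in $Z$ is $Z$-bounded.
\item[(2)] If $X$ has finite length and $D_X$ is $Z$-bounded, then $D_X$ is supported in $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
We recall three facts from \cite[Section 24]{Lu1}.
The trace functions of the Frobenius-stable equivariant intersection complexes supported in a closed invariant subset of the nilpotent cone span the invariant functions supported there.
Those attached by the Springer correspondence to some $F\in\Irr(W_x)$, say $\chi_F$, span the same space as the Green functions, and the others are orthogonal to this space.
This space contains the characteristic function of the rational points of each geometric orbit.

Let $m^{un}$ be the orthogonal projection of $m=m_{D,x}$ to the span of the Green functions.
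By their orthogonality relations,
$$m^{un}=|W_x|^{-1}\sum_{\omega'\in W_x\omega}a_{D,x}(\omega')\,Q_{\omega'}.$$
Moreover $Q_{\omega'}=\sum_F\mathrm{tr}(\omega',\tilde F)\chi_F$ for suitable extensions $\tilde F$ of the $\omega$-stable $F$.
So $\chi_F$ occurs in $m^{un}$ exactly when $F$ is a type of $a_{D,x}$.

Let $Z_x=\{\ms y:G.\ms y\subset Z\}$, a closed set.
In case (1), $m$ is supported in $Z_x$ by Lemma \ref{lem:support}.
Hence so is every $\chi_F$ that occurs in $m^{un}$.

In case (2), choose the dilate so that $m\ge0$.
By hypothesis $m^{un}$ is supported in $Z_x$.
The sum of $m$ over the rational points of a geometric orbit equals the sum of $m^{un}$, so it vanishes for orbits outside $Z_x$.
Since $m\ge0$, the function $m$ vanishes outside $Z_x$.
Now apply Lemma \ref{lem:support}.
\end{proof}

\subsection{Representations of Depth Zero}

The Kawanaka wavefront set of an irreducible representation of $\bfL_x(\Fq)$ is the largest geometric orbit for which it occurs in a generalised Gelfand--Graev representation \cite{Lu3,AA}.
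The next statement is one half of \cite[Corollary 0.2]{Ok}.
The proof there uses the exponential map on all topologically nilpotent elements, which limits the ramification of $k$.
We need arbitrarily ramified fields, so we argue differently.

\begin{proposition}\label{prop:depth0}
Let $\bfG$ be split and let $X$ be irreducible of depth zero.
Suppose that for every $x$ the Kawanaka wavefront set of each constituent of $X^{\bfG_{x,0+}}$ has saturation in $Z$.
Then $D_X$ is supported in $Z$.
\end{proposition}
\begin{proof}
For $r>0$, say that $\mathcal C\in\mf g_{x,-r}/\mf g_{x,(-r)+}$ \emph{occurs} if the character of $\bfG_{x,r}$ that it defines occurs in $X$.
Since $X$ has depth zero, such a coset contains a nilpotent element \cite{MP}.
Suppose $D_X$ is not supported in $Z$.
By the proofs of Lemmas \ref{lem:support} and \ref{lem:positive}, some $\mathcal C$ with $\mathcal L(\mathcal C)\not\subset Z$ occurs.
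Choose one for which $\dim\mathcal L(\mathcal C)$ is maximal.

Take a triple as in (D1), with cocharacter $\lambda$.
For $0\le t\le r$ put
$$x_t=x+\tfrac12(r-t)\lambda,\qquad \mathcal C_t=\ms e+\mf g_{x_t,(-t)+}.$$
Then $\ms e\in\mf g_{x_t,-t}$ and $\ms f\in\mf g_{x_t,t}$, so $\mathcal L(\mathcal C_t)=\mathcal L(\mathcal C)$.
We claim that $\mathcal C_t$ occurs for all $0<t\le r$.
For $t$ close to $s>0$ we have
$$\bfG_{x_s,s+}\subset\bfG_{x_t,t+}\subset\bfG_{x_t,t}\subset\bfG_{x_s,s}.$$
If $\mathcal C_s$ occurs, then $\mathcal C_t$ occurs by restriction.
If $\mathcal C_t$ occurs, then some coset $\mathcal C'\subset\mathcal C_t$ of $\mf g_{x_s,(-s)+}$ occurs.
By (D2) the closure of $\mathcal L(\mathcal C')$ contains $\mathcal L(\mathcal C)$, and by maximality the two orbits are equal.
By (D2) again, $\mathcal C'$ contains a conjugate of $\ms e$ under $\bfG_{x_t,0+}\subset\bfG_{x_s,0}$.
So $\mathcal C'$ is conjugate to $\mathcal C_s$, which therefore occurs.
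The claim follows because $(0,r]$ is connected.

For small $t>0$ we have $\bfG_{x_0,0+}\subset\bfG_{x_t,t+}$.
The image of $\bfG_{x_t,t}$ in $\bfL_{x_0}(\Fq)$ is the unipotent group with $\lambda$-weights $\le-2$, and $\mathcal C_t$ gives it the character attached to the reduction $\bar{\ms e}$ of $\ms e$.
This character induces to a multiple of the generalised Gelfand--Graev representation of $\bar{\ms e}$.
Thus $\bar{\ms e}$ lies in the closure of the Kawanaka wavefront set of a constituent of $X^{\bfG_{x_0,0+}}$.
By (D3) we get $\mathcal L(\mathcal C)\subset Z$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:spherical}
Let $\bfG$ be split.
Take an $\mf{sl}_2$-triple for an orbit $\OO^\vee$, with neutral element $h^\vee$, and let $t$ lie in a torus of $G^\vee$ that centralises the triple.
If $X$ is spherical with Satake parameter $tq^{h^\vee/2}$, then $D_X$ is supported in the closure of $d(\OO^\vee)$.
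\end{corollary}
\begin{proof}
The centraliser of the torus is dual to a Levi subgroup $\bfM$.
The representation $X$ is a subquotient of the representation induced from an unramified twist of the spherical representation of $\bfM(k)$ with parameter $q^{h^\vee/2}$.
By Lemma \ref{lem:positive}(2) we may assume $t=1$.
Then $X$ is a constituent of the pullback of the corresponding representation of the adjoint group, so we may assume $\bfG$ adjoint.
The hypothesis of Proposition \ref{prop:depth0} is now what is proved in \cite[Section 3.2]{Ok}.
That computation uses only the Iwahori--Hecke algebra and Springer theory, so it is valid over any $k$.
\end{proof}

\section{Weyl Group Representations and Duality}

\subsection{An Inequality from Affine Cells}

\paragraph{Two-Sided Cells}
Let $C_w$ be the Kazhdan--Lusztig basis of the Hecke algebra of the affine Weyl group $W\ltimes Q$, with parameter $q$ or $1$.
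We normalise it so that $C_w$ kills the trivial module for $w\ne1$.
We use the following results of Lusztig \cite{Lu2}, Bezrukavnikov \cite{Be} and Kato \cite{Kat}.
\begin{enumerate}
\item[(C1)] The two-sided cells are in order-preserving bijection with $\mathcal N_o$, the cell $\{1\}$ corresponding to the regular orbit.
\item[(C2)] To a simple module $S$ is attached an orbit $\OO(S)$, namely the smallest orbit of a cell containing a $w$ with $C_wS\ne0$.
It is the nilpotent part of the Kazhdan--Lusztig parameter of $S$, normalised so that the trivial module has regular orbit.
At parameter $1$, let $\sigma$ be a character of $Q$, let $W_\sigma$ be the Weyl group of the roots on which $\sigma$ is trivial, and let $F\in\Irr(W_\sigma)$.
Each constituent of $\Ind_{W_\sigma\ltimes Q}^{W\ltimes Q}(F\otimes\sigma)$ is attached to the saturation of the Springer support of $F$.
\item[(C3)] Regard $W^y$ as the stabiliser of $y$ in $W\ltimes Q$, conjugated to a standard parabolic subgroup.
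The cell of $W^y$ attached to $E\in\Irr(W^y)$ lies in the cell whose orbit is the Springer support of the truncated induction $j_{W^y}^WE^{sp}$.
\end{enumerate}

For $x\in V$ and $y\in V^*$, the formula
$$\chi_{x,y}(w)=e^{2\pi i\langle x-wx,\,y\rangle}$$
defines a character of $W_x\cap W^y$.
Let $H^\vee\subset G^\vee$ be the pseudo-Levi subgroup with Weyl group $W^y$, and let $H$ be its dual group.

\begin{proposition}\label{prop:cell}
Let $F\in\Irr(W_x)$ and $E\in\Irr(W^y)$, and suppose
$$\Hom_{W_x\cap W^y}(F,E\otimes\chi_{x,y})\ne0.$$
\begin{enumerate}
\item[(1)] $\OO_x(F)$ lies in the closure of the Springer support of $j_{W^y}^WE^{sp}$.
\item[(2)] If $\OO_H^\vee$ is an orbit of $H^\vee$ with $\OO^{sp}_H(E)\le d_H(\OO_H^\vee)$, then $\OO_x(F)\le d(G^\vee.\OO_H^\vee)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider $\Ind_{W_x\ltimes Q}^{W\ltimes Q}(F\otimes e^{2\pi i\langle x,\cdot\rangle})$.
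The element of the stabiliser of $y$ with linear part $w$ has translation part $y-wy$, and $\langle x,y-wy\rangle=\langle x-w^{-1}x,y\rangle$.
By Mackey's formula, the restriction of our module to this stabiliser contains $\Ind_{W_x\cap W^y}^{W^y}(F\otimes\chi_{x,y}^{-1})$, and hence contains $E$.

Choose a simple constituent $S$ containing $E$.
By (C2), $\OO(S)=\OO_x(F)$.
Some $C_w$ with $w$ in the cell of $E$ acts non-trivially on $E$, and hence on $S$.
Now (C2) and (C3) give (1).

The inclusion of a parabolic subgroup preserves the order on cells.
So by (C1) and (C3), the orbit in (1) can only increase if we replace $E^{sp}$ by the special representation attached to $d_H(\OO_H^\vee)$.
The resulting orbit is the value of Sommers' duality $d_S$ \cite{So} at a pair $(G^\vee.\OO_H^\vee,C)$; see also \cite[Section 2.2]{Ok}.
Finally $d_S(\OO^\vee,C)\le d_S(\OO^\vee,1)=d(\OO^\vee)$ for every pair $(\OO^\vee,C)$, by \cite[Proposition 2.3]{Ac}.
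\end{proof}

The next consequence is needed only for the principal series.
With $H$ as above, let $Q_H^\vee$ be its coroot lattice and put $A_0=W^y\ltimes Q_H^\vee$.
The cells of $A_0$ correspond to the nilpotent orbits of $H^\vee$.
The stabiliser $W_{x,H}$ of $x$ in $A_0$ is the Weyl group of the roots of $H$ that lie in $\Phi_x$.

\begin{corollary}\label{cor:ps}
Let $F_0\in\Irr(W_{x,H})$ be special and put $F=j_{W_{x,H}}^{W_x}F_0$.
Let $\OO_H^\vee$ be the orbit of the cell of $A_0$ that contains the cell of $F_0\otimes\sgn$.
Then $\OO_x(F)\le d(G^\vee.\OO_H^\vee)$.
\end{corollary}
\begin{proof}
Let $A=W^y\ltimes Q^\vee$.
The stabiliser of $x$ in $A$ is $W_x\cap W^y$.
Choose a constituent $\zeta$ of the restriction of $F\otimes\sgn$ to this group that lies over $F_0\otimes\sgn$.
Let $I\subset\C[A_0]$ be the ideal spanned by the $C_w$ whose orbit is not $\ge\OO_H^\vee$.
It is normalised by $A$.
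As $F_0\otimes\sgn$ occurs in $\C[A_0]/I$, the representation $\zeta$ occurs in the induced module $\C[A]/I\C[A]$.
A simple quotient $S$ of the submodule generated by a copy of $\zeta$ contains $\zeta$ and is killed by $I$.

By Clifford theory, $S$ is a summand of $\Ind_{W'\ltimes Q^\vee}^A(F_1\otimes\sigma)$.
Here $\sigma$ is a character of $Q^\vee$, the group $W'$ is the Weyl group of the coroots of $H$ on which $\sigma$ is trivial, and $F_1\in\Irr(W')$.
Let $\OO_1^\vee$ be the Springer support of $F_1$ on the dual side.
By (C2), $H^\vee.\OO_1^\vee\ge\OO_H^\vee$.

It follows that $F\otimes\sgn$ occurs in the restriction to $W_x$ of $\Ind_{W'\ltimes Q^\vee}^{W\ltimes Q^\vee}(F_1\otimes\sigma)$.
This restriction does not change when $\sigma$ is deformed to its unitary part $e^{2\pi i\langle\cdot,z\rangle}$, $z\in V^*$.
Induce in stages through $W^z\ltimes Q^\vee$ and apply Mackey's formula.
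After conjugating $(x,F)$ by $W$, we find $F_2\in\Irr(W^z)$ containing $F_1$ such that
$$\Hom_{W_x\cap W^z}(F,F_2\otimes\sgn\otimes\chi_{x,z})\ne0.$$
Let $M^\vee\subset G^\vee$ be the pseudo-Levi with Weyl group $W^z$.
The coroots defining $W'$ are the roots of $M^\vee$ that are integral on $y+\epsilon\log|\sigma|$, for small $\epsilon>0$.
So Proposition \ref{prop:cell}(1), for the group $M^\vee$ and with second point $0$, gives $M^\vee.\OO_1^\vee\le\OO^{sp}_{M^\vee}(F_2)$.
Applying $d_M$ gives $\OO_M^{sp}(F_2\otimes\sgn)\le d_M(M^\vee.\OO_1^\vee)$.
Proposition \ref{prop:cell}(2) now yields $\OO_x(F)\le d(G^\vee.\OO_1^\vee)\le d(G^\vee.\OO_H^\vee)$.
\end{proof}

\subsection{From Springer Supports to Families}

Proposition \ref{prop:bounded} bounds Springer supports, but Proposition \ref{prop:cell} asks for a bound on families, which is stronger.
We bridge the gap by using all pairs at once.

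\begin{proposition}\label{prop:family}
Let $b$ be a function on $W\vartheta$, invariant under conjugation by $W$.
Suppose that for every pair $(x,\omega)$, each type $F$ of the function $\omega'\mapsto b(\dot\omega')$ on $W_x\omega$ satisfies $\OO_x(F)\subset Z$.
Then $\OO^{sp}(E)\subset Z$ for every type $E$ of $b$.
\end{proposition}

The proof uses the Kawanaka characters of Brunat, Dudas and Taylor.
Let $\bfL$ be an adjoint group over a finite field of large characteristic, and let $\rho$ be a unipotent character with Kawanaka wavefront set $\OO$.
By \cite[Theorem B]{BDT} and the character formula for Kawanaka characters proved there, there is a character $\kappa_\rho$ with the following properties.
\begin{enumerate}
\item[(K1)] It is a summand of a generalised Gelfand--Graev character for $\OO$, and $\rho$ is its only constituent in the family of $\rho$.
\item[(K2)] For $s$ semisimple, the function $u\mapsto\kappa_\rho(su)$ on the unipotent elements of $C^\circ_\bfL(s)$ is a linear combination of generalised Gelfand--Graev characters of $C^\circ_\bfL(s)$ attached to elements of $\OO$.
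It vanishes unless $s^N=1$.
\end{enumerate}
Here $N$ is a common multiple of the orders of the finite groups, called admissible coverings, that are constructed in \cite{BDT}.
It depends only on the root system.
These results are stated for simple groups, and they pass at once to products and restrictions of scalars.

\begin{proof}[Proof of Proposition \ref{prop:family}]
The statement does not involve $k$.
So we may choose a large prime $\ell\equiv1\bmod N$ and let $\bfL$ be the adjoint group of type $(\Phi,\vartheta)$ over $\mathbb F_\ell$.
Form the combination of Deligne--Lusztig characters
$$R=|W|^{-1}\sum_{v\in W\vartheta}b(v)\,R_{\bfT_v}^\bfL(1).$$

Let $s\in\bfT_v(\mathbb F_\ell)$ satisfy $s^N=1$.
Write $s=(Nx)(\zeta)$, with $\zeta\in\mathbb F_\ell$ a primitive $N$-th root of unity and $x\in N^{-1}P^\vee$.
As $s$ is rational, $x-vx\in P^\vee$.
Hence $v=\dot\omega$ for a pair $(x,\omega)$, and $C_\bfL^\circ(s)$ has roots $\Phi_x$.
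The Deligne--Lusztig character formula gives
$$R(su)=|W_x|^{-1}\sum_{\omega'\in W_x\omega}b(\dot\omega')\,Q_{\omega'}(u).$$
By hypothesis this vanishes when $u\notin Z$.

Let $*$ denote Alvis--Curtis duality.
It is an isometry, and up to sign it commutes with passage from $f$ to the function $u\mapsto f(su)$ on $C_\bfL^\circ(s)$ \cite[Chapter 8]{DM}.
The dual of the generalised Gelfand--Graev character of $u_0$ is supported on classes whose closure contains $u_0$ \cite[Sections 6--8]{Lu3}.
By (K2), $\kappa_\rho^*$ is therefore supported on elements $su$ with $s^N=1$ and with $\OO$ in the closure of the class of $u$.
Thus
\begin{equation}\label{eq:orth}
\langle R^*,\kappa_\rho\rangle=\langle R,\kappa_\rho^*\rangle=0\quad\text{whenever }\OO\not\subset Z.
\end{equation}

Suppose $R^*$ has a constituent $\rho$ whose wavefront set $\OO$ is not in $Z$, and choose $\OO$ maximal.
By (K1), every other unipotent constituent of $\kappa_\rho$ has wavefront set strictly larger than $\OO$, and so does not occur in $R^*$.
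This contradicts \eqref{eq:orth}.

Finally, $R^*$ is a combination with non-zero coefficients of the almost characters attached to $E\otimes\sgn$, where $E$ runs over the types of $b$.
These are linearly independent.
The one attached to $E\otimes\sgn$ lies in the span of the unipotent characters with wavefront set $\OO^{sp}(E)$ \cite{Lu3}.
So $\OO^{sp}(E)\subset Z$.
\end{proof}

\section{Endoscopy and Base Change}

\subsection{Endoscopic Transfer of Nilpotent Distributions}

\paragraph{The Transfer}
Let $\bfH$ be an endoscopic group of $\bfG$, attached to an element $s$ of finite order modulo the centre of $G^\vee$.
Write $f\mapsto f^\bfH$ for the Langlands--Shelstad transfer on Lie algebras, and $\Delta$ for the transfer factor \cite{LS}.
The transfer exists, and it commutes with the Fourier transform up to a non-zero constant \cite{Wa1,Ngo}.
A stable nilpotent distribution $D^\bfH$ on $\mf h(k)$ gives the nilpotent distribution $f\mapsto D^\bfH(f^\bfH)$ on $\mf g(k)$.
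This operation commutes with dilation by squares, up to a scalar.

Near the identity the transfer factors of the group and of the Lie algebra agree up to a constant \cite[Section 2]{Wa1}.
By homogeneity, the germ of a stable virtual character is therefore stable, and the germ of its transfer is a non-zero multiple of the transfer of its germ.
If the character lives on a $z$-extension of $\bfH$, its germ is regarded as a distribution on $\mf h(k)$.

Suppose $\bfH$ is unramified.
Choose $y\in V^*$ such that $\exp(2\pi iy)$ equals $s$ modulo the centre.
The Weyl group of $\bfH$ is $W^y$, and its Frobenius action determines a coset $W^y\vartheta_\bfH\subset W\vartheta$.
Let $b$ be the function \eqref{eq:a} of $D^\bfH$ at a hyperspecial point of $\bfH$.
It is a function on $W^y\vartheta_\bfH$, which we extend by zero to $W\vartheta$.

\begin{lemma}\label{lem:transfer}
Let $D$ be the transfer of $D^\bfH$, and let $(x,\omega)$ be a pair for $\bfG$.
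If $\bfH$ is ramified then $a_{D,x}=0$.
Otherwise, after possibly replacing $y$ by $-y$, there is a constant $c\ne0$ such that for all $\omega'\in W_x\omega$,
\begin{equation}\label{eq:transfer}
a_{D,x}(\omega')=c\sum_{u\in W^y\backslash W}b(u\dot\omega'u^{-1})\,e^{2\pi i\langle u(x-\dot\omega'x),\,y\rangle}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\bfT=\bfT_{\omega'}$, and choose an integral $\ms Y\in\mf t(k)$ on which all roots take unit values.
Give $\bfT_{0+}$ volume $1$ and put
$$f_{\ms Y}=\mathrm{vol}(\bfG_{x,0+})^{-1}\,1_{\ms Y+\mf g_{x,0+}}.$$
Every element of $\ms Y+\mf g_{x,0+}$ is $\bfG_{x,0+}$-conjugate to an element of $\ms Y+\mf t_{0+}$, and no two elements of the latter set are geometrically conjugate.
So the orbital integral of $f_{\ms Y}$ is $1$ on the orbits that meet $\ms Y+\mf t_{0+}$, and $0$ on all others.

The Fourier transform $\hat f_{\ms Y}$ is a constant multiple of $\psi(\ms B(\ms Y,\cdot))1_{\mf g_{x,0}}$.
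By Springer's hypothesis \cite{Kaz}, the Fourier transform of the $\bfL_x(\Fq)$-orbit of the reduction of $\ms Y$ agrees on nilpotent elements with $\epsilon_\bfT Q_{\omega'}$, up to a constant depending only on $\bfL_x$.
Here $\epsilon_\bfT=(-1)^{\mathrm{rk}_k\bfT}$.
Since $m_{D,x}$ is invariant, we obtain
\begin{equation}\label{eq:fourier}
D(\hat f_{\ms Y})=c_x\,\epsilon_\bfT\,a_{D,x}(\omega'),
\end{equation}
with $c_x\ne0$ independent of $\omega'$ and $\ms Y$.

A ramified $\bfH$ has no unramified maximal torus.
In that case $f_{\ms Y}$ transfers to $0$, hence so does $\hat f_{\ms Y}$, and $a_{D,x}=0$.

Let $\bfH$ be unramified.
The stable classes in $\mf h(k)$ that correspond to $\ms Y$ are indexed by the $u\in W^y\backslash W$ with $u\dot\omega'u^{-1}\in W^y\vartheta_\bfH$.
Each has a representative $\ms Y_u$ in the hyperspecial lattice, lying in a torus of type $u\dot\omega'u^{-1}$.
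Likewise $\ms Y$ is stably conjugate to an element $\ms Y^*$ of the hyperspecial lattice of $\mf g^*(k)$.
As $\ms Y^*$ has regular semisimple reduction, Lang's theorem shows that it is $\bfG^*(k)$-conjugate into the Kostant section.
So $\Delta(\ms Y_u,\ms Y^*)=1$ in the normalisation of \cite{Kot}.

The tori of $\ms Y$ and $\ms Y^*$ are obtained by twisting with $\omega'$ and with its linear part $\dot\omega'$.
The cocycle that compares them therefore sends Frobenius to $\lambda(\varpi)$ times a unit, where $\lambda=x-\dot\omega'x$ is the translation part of $\omega'$ (cf. \cite[Section 2]{DR}).
Under Tate--Nakayama duality it corresponds to $\lambda$.
The definition of the relative transfer factor \cite[Section 3.4]{LS} gives
$$\Delta(\ms Y_u,\ms Y)=c'\,e^{\pm2\pi i\langle u\lambda,y\rangle},$$
where $c'$ and the sign do not depend on $\omega'$, $u$ or $\ms Y$.
In particular the factor is constant on $\ms Y+\mf t_{0+}$.
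So $\sum_u\Delta(\ms Y_u,\ms Y)f_{\ms Y_u}$ is a transfer of $f_{\ms Y}$.

Take Fourier transforms and apply \eqref{eq:fourier} on both groups.
The tori of $\ms Y$ and $\ms Y_u$ are isomorphic, so the signs $\epsilon_\bfT$ cancel, and \eqref{eq:transfer} follows.
\end{proof}

\begin{theorem}\label{thm:endo}
Let $D^\bfH$ be a stable nilpotent distribution on $\mf h(k)$, and let $\OO_H^\vee$ be a nilpotent orbit of $H^\vee$.
If $\bfH$ is unramified, assume that the transfer of $D^\bfH$ to every inner form of $\bfH$ is supported in the closure of $d_H(\OO_H^\vee)$.
Then the transfer $D$ of $D^\bfH$ to $\mf g(k)$ is $Z$-bounded, where $Z$ is the closure of $d(G^\vee.\OO_H^\vee)$.
\end{theorem}
\begin{proof}
The hypothesis is preserved by dilation, so it suffices to bound the types of $a_{D,x}$.
By Lemma \ref{lem:transfer} we may assume $\bfH$ unramified.

First apply the lemma to the inner forms of $\bfH$, with $s=1$.
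At a pair for such an inner form, the function \eqref{eq:a} of the transfer of $D^\bfH$ is a non-zero multiple of $\omega'\mapsto b(\dot\omega')$.
By Proposition \ref{prop:bounded}(1), $b$ satisfies the hypothesis of Proposition \ref{prop:family} for $\bfH$.
Hence
\begin{equation}\label{eq:familybound}
\OO_H^{sp}(E)\le d_H(\OO_H^\vee)\quad\text{for every type $E$ of $b$ on }W^y\vartheta_\bfH.
\end{equation}

Now let $F$ be a type of $a_{D,x}$.
It is a type of one of the summands in \eqref{eq:transfer}.
Conjugating $(x,\omega,F)$ by $u$, we may assume that this summand is
$$f(\omega')=b(\dot\omega')\,e(\omega'),\qquad e(\omega')=e^{2\pi i\langle x-\dot\omega'x,\,y\rangle}.$$
The function $f$ is supported on a single coset of $W_x\cap W^y$.
For $w$ in this group we have $x-w\dot\omega'x=(x-wx)+w(x-\dot\omega'x)$, with $x-\dot\omega'x\in P^\vee$ and $w^{-1}y-y\in Q$.
Therefore $e(w\omega')=\chi_{x,y}(w)\,e(\omega')$.

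So every constituent of the $(W_x\cap W^y)$-module generated by $f$ occurs in $E\otimes\chi_{x,y}^{-1}$ for some type $E$ of $b$.
Frobenius reciprocity gives $\Hom_{W_x\cap W^y}(F,E\otimes\chi_{x,y}^{-1})\ne0$ for such an $E$.
As $E$ and $F$ are real, we may replace $\chi_{x,y}^{-1}$ by $\chi_{x,y}$.
Proposition \ref{prop:cell}(2) and \eqref{eq:familybound} give $\OO_x(F)\subset Z$.
\end{proof}

\subsection{Cyclic Base Change}

Let $k'/k$ be a cyclic extension of degree $n$, with Galois group $\langle\sigma\rangle$.
A \emph{twisted character} of an irreducible representation $X'$ of $\bfG(k')$ is the character on $\bfG(k')\sigma$ of an extension of $X'$ to $\bfG(k')\rtimes\langle\sigma\rangle$.
It is a locally integrable function \cite{Cl}.
We allow $p$ to divide $n$.

\begin{theorem}\label{thm:bc}
Let $\Theta$ be a linear combination of twisted characters of representations $X'$ with $D_{X'}$ supported in $Z$.
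Let $D$ be a nilpotent distribution on $\mf g(k)$ such that $\Theta(\exp(\ms Y)\sigma)=\hat D(\ms Y)$ for all small regular semisimple $\ms Y\in\mf g(k)$.
Then $D$ is supported in $Z$.
\end{theorem}
\begin{proof}
Extend $\ms B$ to the $k$-vector space $\mf g(k')$ as $n^{-1}\mathrm{Tr}_{k'/k}\ms B$.
Then $\mf g(k')$ is the orthogonal sum of $\mf g(k)$ and $\mf g'=(1-\sigma)\mf g(k')$.
Choose a lattice $\Lambda_0\subset\mf g(k)$ and a $\sigma$-stable lattice $\Lambda_1\subset\mf g'$, and put $\Lambda=\Lambda_0\oplus(1-\sigma)\Lambda_1$.
For large $r$ the set $U_r=\exp(\varpi^r\Lambda)$ is a $\sigma$-stable group.
The map
\begin{equation}\label{eq:coords}
(\ms Y_0,\ms Y_1)\mapsto\exp(\ms Y_1)\exp(\ms Y_0)\,\sigma(\exp(-\ms Y_1))
\end{equation}
is then a bijection from $\varpi^r\Lambda_0\times\varpi^r\Lambda_1$ onto $U_r$ that takes Haar measure to Haar measure.
The logarithm of the right side is congruent to $\ms Y_0+(1-\sigma)\ms Y_1$ modulo $\varpi^{2r-c}\Lambda$, for a constant $c$.

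Let $\ms A\in\mf g(k)$ lie outside $Z$.
Take any $m$ so large that $\ms A+\varpi^m\Lambda^\perp$ misses $Z$.
For $r$ large compared with $m$,
$$\xi(\exp\ms Y)=\psi(\ms B(\varpi^{-r-m}\ms A,\ms Y))$$
is a $\sigma$-invariant character of $U_r$.
Its multiplicity in $X'$ is a multiple of the value of $D_{X'}$ on $\varpi^{-r-m}(\ms A+\varpi^m\Lambda^\perp)$.
This is zero, because $Z$ is a cone.
Hence
$$\int_{U_r}\Theta(g\sigma)\,\overline{\xi(g)}\,dg=0.$$
In the coordinates \eqref{eq:coords} the integrand is $\hat D(\ms Y_0)\overline{\xi(\exp\ms Y_0)}$.
So $D$ vanishes on the characteristic function of $\varpi^{-r-m}(\ms A+\varpi^m\Lambda_0^\perp)$.
For $r+m$ even this value is a polynomial in $q^{r+m}$, by homogeneity.
It vanishes for all large $r$, and therefore also for $r+m=0$.
Thus $D$ vanishes on all small balls about every point outside $Z$.
\end{proof}

\paragraph{Aubert Duality}
Let $\ms D=\sum_P(-1)^{\dim A_P}\,i_P\circ r_P$ be Aubert's operator, where $A_P$ is the split centre of a Levi factor of $P$.
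It sends an irreducible $X$ to $\pm\AZ(X)$ \cite{Au}.
The same formula defines $\ms D$ on twisted characters.
The sum is then over the classes of parabolic subgroups normalised by an element of $\bfG(k')\sigma$, and $A_P$ is the split centre of the twisted Levi factor.

Aubert's complex is functorial and has cohomology $\AZ(X')$ in a single degree.
Only its $\sigma$-stable terms contribute to a twisted trace.
So $\ms D$ sends a twisted character of $X'$ to a multiple of a twisted character of $\AZ(X')$.

Say that a combination $\Theta$ of twisted characters \emph{lifts} a stable virtual character $S$ of $\bfG^*(k)$ if $\Theta(\delta\sigma)=S(\gamma)$ whenever the strongly regular element $\gamma$ is a norm of $\delta$.
The next lemma is the base change case of a result of Hiraga \cite{Hi} and Xu \cite[Appendix A]{Xu}.
We recall the argument, since we need it for groups that are not quasi-split.

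\begin{lemma}\label{lem:aubert}
If $\Theta$ lifts $S$, then $\ms D\Theta$ lifts $\ms DS$.
\end{lemma}
\begin{proof}
Let $g$ be strongly regular, in $\bfG^*(k)$ or in $\bfG(k')\sigma$, and let $A$ be the maximal split torus of its centraliser.
The parabolic subgroups $P$ normalised by $g$ correspond to the facets of the root hyperplane arrangement in $X_*(A)\otimes\R$, and $A_P\subset A$ is the subtorus spanned by the facet.

Let $I$ be the character multiplied by the square root of the absolute value of the Weyl discriminant.
By Casselman's theorem, the corresponding function $I_P$ for the normalised Jacquet module has the following description.
The function $a\mapsto I_P(ag)$ is the unique $A_P(k)$-finite function that equals $I(ag)$ for all $a\in A_P(k)$ sufficiently contracting on the unipotent radical of $P$.
By the induced character formula, the corresponding function for the Aubert dual takes the value $\sum_P(-1)^{\dim A_P}I_P(g)$ at $g$.
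For the twisted versions of these two formulas see \cite{Rog,HL}.

If $\gamma$ is a norm of $\delta$, the centralisers of $\gamma$ and $\delta\sigma$ are isomorphic over $k$, compatibly with the two arrangements.
The element $a\delta$ has norm $a^n\gamma$, and the two discriminants agree up to a constant.
So the two sums agree term by term.
\end{proof}

\section{The Upper Bound Conjecture}

\subsection{The Local Langlands Correspondence}\label{sec:hyp}

We assume given a correspondence for $\bfG$ and for the groups obtained from it by repeatedly taking Levi subgroups, inner forms, endoscopic groups, $z$-extensions and finite extensions of the base field.
For a tempered parameter $\varphi$, write $\Pi_\varphi(\bfG)$ for its packet, which is empty if $\varphi$ is not relevant.
Write $S_\varphi$ for the stable character on $\bfG^*(k)$, and $\OO^\vee_\varphi$ for the orbit defined by $\varphi|_{\mathrm{SL}_2}$.
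We use the following properties; see \cite{Kal1} for (E) and \cite{KS,Kal2} for (B).
\begin{enumerate}
\item[(L)] Every tempered representation lies in a tempered packet.
The Langlands quotient attached to a tempered representation $Y$ of $\bfM(k)$ has orbit $G^\vee.\OO^\vee(Y)$.
\item[(U)] If $\bfG$ is split and the tempered parameter $\varphi$ is trivial on inertia, then $\Pi_\varphi(\bfG)$ contains $\AZ(X)$, for a spherical $X$ with Satake parameter $\varphi(\mathrm{Fr})q^{h^\vee/2}$.
\item[(E)] The members $Y$ of $\Pi_\varphi(\bfG)$ correspond to distinct irreducible characters $\langle\cdot,Y\rangle$ of the component group $\mathcal S_\varphi$ of the centraliser of $\varphi$, taken in a finite cover of $G^\vee$.
If $s$ has finite order in this centraliser, with endoscopic group $\bfH$ and parameter $\varphi_\bfH$, then
$$\Trans_\bfH^\bfG S_{\varphi_\bfH}=e(\bfG)\sum_{Y\in\Pi_\varphi(\bfG)}\langle s,Y\rangle\,\Theta_Y,$$
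where $e(\bfG)$ is the Kottwitz sign.
\item[(B)] If $k'/k$ is cyclic and $\varphi'$ is the restriction of $\varphi$ to $k'$, some linear combination of twisted characters of members of $\Pi_{\varphi'}(\bfG_{k'})$ lifts $S_\varphi$.
\end{enumerate}
Property (U) holds if the correspondence extends that of Kazhdan and Lusztig \cite{KL}, in which case $\AZ(X)$ is a generic member of the packet.
In (E), $\varphi_\bfH$ is a tempered parameter of a $z$-extension of $\bfH$, which we take to be unramified when $\bfH$ is.
By construction $G^\vee.\OO^\vee_{\varphi_\bfH}=\OO^\vee_\varphi$.

\subsection{The General Case}

\begin{theorem}\label{thm:main}
Assume \textup{(L), (U), (E)} and \textup{(B)}.
For every irreducible representation $X$ of $\bfG(k)$, the distribution $D_X$ is supported in the closure of $d(\OO^\vee(\AZ(X)))$.
\end{theorem}
\begin{proof}
We first reduce to the tempered case, as in \cite{HLLS}.
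Write $\AZ(X)$ as the Langlands quotient attached to a tempered $Y$ on $\bfM(k)$ and an unramified character $\nu$.
Aubert duality commutes with induction, so $X$ is a subquotient of the representation induced from $\AZ(Y)\otimes\nu$.
By (L) and Lemma \ref{lem:positive}(2), it suffices to prove the following statement for all tempered $\varphi$.
\begin{quote}
$\mathcal P(\bfG,\varphi)$: for every $Y\in\Pi_\varphi(\bfG)$, the distribution $D_{\AZ(Y)}$ is supported in the closure $Z$ of $d(\OO^\vee_\varphi)$.
\end{quote}
We prove it by induction on $|\Phi|$, for all finite extensions of $k$ at once.
Tori are trivial, and we may assume that the packet is not empty.

\emph{Step 1: one member suffices.}
Represent each element of $\mathcal S_\varphi$ by an element of finite order, chosen central when possible.
Fourier inversion in (E) expresses $\Theta_Y$ through transfers.
The central elements together contribute a non-zero multiple of $\Trans_{\bfG^*}^\bfG S_\varphi$.
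The operator $\ms D$ preserves stability and commutes with transfer up to sign \cite{Hi}.
Hence
\begin{equation}\label{eq:inversion}
\Theta_{\AZ(Y)}=c_Y\Trans_{\bfG^*}^\bfG\ms DS_\varphi+\sum_{\bfH}c_{Y,\bfH}\Trans_\bfH^\bfG\ms DS_{\varphi_\bfH},\qquad c_Y\ne0,
\end{equation}
where each $\bfH$ has fewer roots than $\bfG$.

Let $\bfH$ be unramified.
By (E) with $s=1$, the transfer of $\ms DS_{\varphi_\bfH}$ to any inner form is a combination of the characters of the duals of members of a packet with parameter $\varphi_\bfH$.
By induction its germ is supported in the closure of $d_H(\OO^\vee_{\varphi_\bfH})$.
Theorem \ref{thm:endo} now shows that the germ of every term in the sum over $\bfH$, ramified or not, is $Z$-bounded.

Let $D_\varphi$ be the germ of $\Trans_{\bfG^*}^\bfG\ms DS_\varphi$.
By \eqref{eq:inversion}, $D_{\AZ(Y)}-c_YD_\varphi$ is $Z$-bounded for every $Y$.
Proposition \ref{prop:bounded} shows that the following are equivalent:
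\begin{enumerate}
\item[(a)] $\mathcal P(\bfG,\varphi)$ holds;
\item[(b)] $D_\varphi$ is $Z$-bounded;
\item[(c)] $D_{\AZ(Y)}$ is supported in $Z$ for one $Y\in\Pi_\varphi(\bfG)$.
\end{enumerate}
The same equivalence holds over every finite extension of $k$.

\emph{Step 2: descent.}
Let $k'/k$ be cyclic of degree $n$, and suppose $\mathcal P(\bfG_{k'},\varphi')$ holds.
Note that $\OO^\vee_{\varphi'}=\OO^\vee_\varphi$.
By (B) and Lemma \ref{lem:aubert}, $\ms DS_\varphi$ is lifted by a combination $\Theta$ of twisted characters of representations $\AZ(Y')$ with $Y'\in\Pi_{\varphi'}(\bfG_{k'})$.
Their germs are supported in $Z$.
For small regular semisimple $\ms Y\in\mf g(k)$, the norms of $\exp(\ms Y)$ are the stable conjugates of $\exp(n\ms Y)$.
So
$$\Theta(\exp(\ms Y)\sigma)=\hat D_\varphi(n\ms Y).$$
Since $Z$ is a cone, Theorem \ref{thm:bc} shows that $D_\varphi$ is supported in $Z$.
Thus (b) holds, and so does $\mathcal P(\bfG,\varphi)$.

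\emph{Step 3: the top of the tower.}
Choose a finite Galois extension of $k$ over which $\bfG$ is split and $\varphi$ is trivial on inertia.
The image of Frobenius is then a semisimple element of the centraliser of $\varphi(\mathrm{SL}_2)$.
After a further unramified extension it lies in the identity component of this centraliser, and hence in a torus of it.
Call the resulting Galois extension $k_1$.
By (U) and Corollary \ref{cor:spherical}, condition (c) holds over $k_1$.
So $\mathcal P$ holds over $k_1$.

The group $\mathrm{Gal}(k_1/k)$ is solvable, so $k_1/k$ is a tower of cyclic extensions.
Applying Step 2 to each of them gives $\mathcal P(\bfG,\varphi)$.
\end{proof}

\subsection{The Principal Series}

Let $\bfG$ be split, with split maximal torus $\bfT$.
The correspondence for the principal series is constructed in \cite{ABPS}.
We use only that it satisfies (L) and that a subquotient of the principal series of a character $\chi$ has the infinitesimal parameter given by $\chi$.
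If the subquotient $Y$ is tempered, this forces $\OO^\vee(Y)$ to be the orbit with neutral element $2\log_q|\chi|$.
Properties (E) and (B) are not used here.

\begin{theorem}\label{thm:ps}
If $X$ is an irreducible subquotient of a principal series of $\bfG(k)$, then $D_X$ is supported in the closure of $d(\OO^\vee(\AZ(X)))$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:positive}(2) we may assume that $Y=\AZ(X)$ is tempered, and then that it is square integrable modulo the centre.
Let $Y$ lie in the principal series of $\chi$.
As $p\nmid|W|$, the stabiliser of $\chi|_{\bfT_{0+}}$ in $W$ is the Weyl group of a Levi subgroup $\bfM$, whose coroots are those on which $\chi|_{\bfT_{0+}}$ is trivial.
Every irreducible representation in the block of $\chi$ is fully induced from $\bfM(k)$ \cite{Ro2}.
Square integrability forces $\bfM=\bfG$.
Twisting by a character of $\bfG(k)$, we may therefore assume that $\chi$ has depth zero.
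We check the hypothesis of Proposition \ref{prop:depth0}.

Taking $\bfG_{x,0+}$-invariants turns parabolic induction and restriction into their Harish-Chandra analogues \cite{MP}.
Grouping the facets of the Coxeter complex of $W$ by the facet for $W_x$ that contains them, one sees that it turns $\ms D$ into Alvis--Curtis duality, up to sign.
So a constituent of $X^{\bfG_{x,0+}}$ is the dual of a constituent $\tau$ of $Y^{\bfG_{x,0+}}$.

After conjugating, $x$ lies in the apartment of $\bfT$ and $\tau$ lies in the principal series of $\bfL_x(\Fq)$ defined by $\chi$.
Let $H$ be the group with the coroots $\alpha^\vee$ for which $\chi\circ\alpha^\vee$ is unramified, so that $H^\vee$ is a pseudo-Levi subgroup of $G^\vee$.
Take an Iwahori subgroup contained in $\bfG_{x,0}$, with its character $\chi$.
By Roche \cite{Ro1}, the Hecke algebra of this type is an extension by a finite group of the Iwahori--Hecke algebra of $H$, and $Y$ corresponds to a discrete series module.
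The real part of the central character of this module is $\log_q|\chi|$.
By \cite{KL}, the orbit $\OO^\vee_1$ of any of its constituents for $H$ therefore saturates to $\OO^\vee(Y)$.
In the normalisation of (C2), $\OO_1^\vee$ is attached to the sign twist of that constituent.

The representation $\tau$ gives a submodule for the finite Hecke algebra of $W_{x,H}$.
Let $F_1\in\Irr(W_{x,H})$ correspond to one of its constituents, and put $F_0=F_1^{sp}$.
By (C2), the cell of $F_0\otimes\sgn$ lies in a cell of $A_0$ with orbit $\OO_H^\vee\ge\OO_1^\vee$, for one of the orbits $\OO_1^\vee$ above.
By Lusztig's description of unipotent supports \cite[Sections 10, 11]{Lu3}, the Kawanaka wavefront set of the dual of $\tau$ is the Springer support of $F=j_{W_{x,H}}^{W_x}F_0$.
Corollary \ref{cor:ps} gives
$$\OO_x(F)\le d(G^\vee.\OO_H^\vee)\le d(\OO^\vee(Y)),$$
and Proposition \ref{prop:depth0} completes the proof.
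\end{proof}

\end{document}
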